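\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\Lp}{\mathbf L_p}
\newcommand{\Qb}{\breve{\mathbf Q}_p}
\newcommand{\Zb}{\breve{\mathbf Z}_p}
\newcommand{\B}{\mathbf B}
\newcommand{\Bt}{\widetilde{\mathbf B}}
\newcommand{\Ainf}{\mathbf A_{\mathrm{inf}}}
\newcommand{\BdR}{\mathbf B_{\mathrm{dR}}}
\newcommand{\Bst}{\mathbf B_{\mathrm{st}}}
\newcommand{\WW}{\mathbb W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fN}{\mathfrak N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ud}{\underline d}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}

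\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[A Cobham theorem for $p$-adic Hahn series]{A Cobham theorem for $p$-adic Hahn series:\\ finite automata and semistable periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11B85, 11F80, 11D88, 11J61}

\begin{document}

\begin{abstract}
An element of $\Cp$ can be expanded as a Hahn series in any uniformizer of a $p$-adic field. In characteristic $p$, by theorems of Christol and Kedlaya, finite automata describe the expansions of algebraic elements. Wang and Yuan showed that this correspondence breaks down in mixed characteristic. We prove that it is replaced by a correspondence with $p$-adic periods: an element of $\Cp$ is generated by a finite weighted automaton in some pair of multiplicatively independent bases if and only if it is a period of a de Rham representation with nonnegative Hodge--Tate weights. In a single base $\pi$, a period is generated by such an automaton if and only if it becomes semistable, with nonnegative weights, after a root of $\pi$ is adjoined. As applications, we determine the algebraic numbers generated by weighted automata, and we give a criterion for the semistable reduction of an abelian variety in terms of the digits of its periods.
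\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notations and conventions}

Fix a prime $p$. We put $k=\overline{\mathbf F}_p$, $\Zb=W(k)$ and $\Qb=\Zb[1/p]$, and we write $\sigma$ for the Frobenius of $\Qb$. By a \textbf{$p$-adic field} we mean a finite extension of $\Qb$ inside $\Cp$. The absolute Galois group of a field $L$ is denoted by $G_L$, so that $G_{\Qb}$ is the inertia group of $\Q_p$. Representations are continuous and finite-dimensional over $\Q_p$. The cyclotomic character $\chi$ has Hodge--Tate weight $1$, and a representation is \textbf{effective} if it is de Rham with nonnegative weights.

Let $K$ be a $p$-adic field of degree $e$ over $\Qb$. A \textbf{base} of $K$ is an element $\varpi=(\pi,\pi^{1/p},\dots)$ of the tilt $\Cp^\flat$, where $\pi$ is a uniformizer of $K$, together with a continuous $k$-embedding of $\Cp^\flat$ into the Hahn field $\Lp^\flat=k((X^\Q))$ sending $\varpi$ to $X$. Such embeddings exist because $\Cp^\flat$ is a completed algebraic closure of $k((\varpi))$. A base determines $\pi^q$ for every $q\in\Q$, and we put $K_T=K(\pi^{1/T})$ for integers $T\geq1$. Two bases are \textbf{independent} if they are multiplicatively independent in $\Cp^\flat$. For instance, bases above $p$ and above $p+p^2$ are independent, and so are two different systems of $p$-power roots of $p$.

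In a given base, every $f\in\Cp$ has a unique \textbf{expansion}
\begin{equation}\label{eq:expansion}
 f=\sum_{q\in\Q,\ 0<q\leq e}a_q\pi^q,\qquad a_q\in\Qb
\end{equation}
(cf.\ Lemma \ref{lem:expansion}). For $K=\Qb$ and $\pi=p$, it is obtained from the $p$-adic Hahn series $f=\sum_q[r_q]p^q$ of Lampert and Poonen \cite{Lam86,Poo93} by collecting exponents modulo $\Z$, that is, $a_q=\sum_{n\in\Z}[r_{q+n}]p^n$.

As in \cite{WY26b}, $\mathbb P$ is the set of sequences $\ud=(d_1,d_2,\dots)$ of digits $0\leq d_i<p$, almost all zero, and $\|\ud\|=\sum_id_ip^{-i}$.

\subsection{Finite automata and $p$-adic periods}

Christol \cite{Chr79} proved that a power series over a finite field is algebraic exactly when a finite automaton computes its coefficients. Kedlaya \cite{Ked01a,Ked17} extended this to Hahn series and thereby described the algebraic closure of $k((X))$. In mixed characteristic his method describes only the completion $\Cp$ \cite{Ked01b}: the automaton is allowed to grow with the precision. Wang and Yuan asked whether the link between automata and algebraicity survives without completion \cite[Question 1.2]{WY26a}. Having determined the order types of the supports of $p$-adic algebraic numbers, they showed that it does not. If $\sum r_qX^q$ is algebraic over $\mathbf F_p((X))$ and its \emph{shadow} $\sum[r_q]p^q$ is algebraic over $\Q_p$, then the shadow lies in some $\Q_p^{\mathrm{un}}(p^{1/T})$ \cite{WY26b}.

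This leaves open what finite automata do describe in $\Cp$. We show that the answer comes from $p$-adic Hodge theory. The relevant automata are weighted ones, as in the regular sequences of Allouche and Shallit \cite{AS92}, with the Frobenius twist used by Kedlaya over infinite coefficient fields \cite{Ked17}.

\begin{definition}\label{def:regular}
For a function $F\colon\mathbb P\to\Qb$ and a digit $i$, put
\[
 (\Lambda_iF)(d_1,d_2,\dots)=\sigma\bigl(F(i,d_1,d_2,\dots)\bigr).
\]
An element $f\in\Cp$ with expansion \eqref{eq:expansion} is \textbf{$\varpi$-regular} if there is an integer $T\geq1$ such that
\begin{enumerate}
\item $a_q=0$ for $q\notin T^{-1}\Z[1/p]$;
\item the functions $\ud\mapsto a_{(m-\|\ud\|)/T}$, $1\leq m\leq eT$, lie in a finite-dimensional $\Qb$-space of functions which is stable under $\Lambda_0,\dots,\Lambda_{p-1}$.
\end{enumerate}
\end{definition}

Equivalently, there are square matrices $M_0,\dots,M_{p-1}$, rows $\ell_m$ and a column $\gamma$ over $\Qb$ such that, for $\ud=(d_1,\dots,d_s,0,\dots)$,
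\[
 a_{(m-\|\ud\|)/T}=\ell_m\,\sigma^{-1}(M_{d_1})\cdots\sigma^{-s}(M_{d_s})\,\sigma^{-s}(\gamma).
\]

\begin{definition}
An element $f\in\Cp$ is a \textbf{period} if its conjugates under $G_{\Qb}$ span a finite-dimensional $\Q_p$-space. For a $p$-adic field $L$, we then write $V_L(f)$ for the $\Q_p$-span of $G_Lf$. We say that $f$ is \textbf{semistable over $L$} (resp.\ \textbf{effective}) if the representation $V_L(f)$ of $G_L$ is semistable (resp.\ effective).
\end{definition}

Since $V_{\Qb}(f)$ is a finite sum of conjugates of $V_L(f)$, neither the property of being de Rham nor the set of weights depends on $L$. Periods are the values of equivariant maps from representations to $\Cp$. They include the algebraic numbers and the Hodge--Tate periods of $p$-divisible groups and abelian varieties. For example,
\begin{equation}\label{eq:example}
 \sum_S(-p)^{|S|}\,p^{\frac p{p^2-1}-\sum_{j\in S}p^{-j}},
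\end{equation}
where $S$ runs over the finite sets of odd positive integers, is a period of a formal group of height $2$ (cf.\ Example \ref{ex:height-two}).

Cobham \cite{Cob69} proved that a sequence which is automatic in two multiplicatively independent bases is eventually periodic; see \cite{Bel07,AB17,SS19} for regular sequences and Mahler functions. Our main result is a theorem of this kind for $\Cp$, in which the numbers that survive a change of base are periods.

\begin{introthm}[cf.\ Section \ref{sec:two-bases}]\label{thm:A}
Let $\varpi$ and $\varpi'$ be independent bases of $p$-adic fields $K$ and $K'$, and let $f\in\Cp$. The following are equivalent:
\begin{enumerate}
\item $f$ is both $\varpi$-regular and $\varpi'$-regular;
\item $f$ is an effective period, and it is semistable over $K(\pi^{1/T})$ and over $K'(\pi'^{1/T})$ for some $T\geq1$.
\end{enumerate}
In particular, an element of $\Cp$ is an effective period if and only if it is regular in some pair of independent bases.
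\end{introthm}

Condition (1) involves no Galois group and no period ring. When $f$ is already known to be a period, one base suffices, and negative weights can be allowed. Let $E$ be the minimal polynomial of $\pi$ over $\Qb$, let $t\in\BdR^+$ be Fontaine's element, and put $\Omega=\theta\bigl(t/E([\varpi])\bigr)\in\Cp^\times$.

\begin{introthm}[cf.\ Section \ref{sec:one-base}]\label{thm:B}
Let $\varpi$ be a base of $K$, let $f$ be a period and let $h\geq0$ be an integer. Then $\Omega^hf$ is $\varpi$-regular if and only if $f$ is semistable over some $K_T$, with weights at least $-h$. In particular, $f$ is $\varpi$-regular if and only if it is effective and semistable over some $K_T$.
\end{introthm}

The proof also gives a result about Galois representations. Put $K_\infty=K(\pi^{1/p^\infty})$. Following Fontaine \cite{Fon90}, a representation of $G_{K_\infty}$ has \textbf{finite height} if its contravariant \'etale $\varphi$-module is spanned by a finitely generated $\varphi$-stable $\Zb[[u]]$-submodule.

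\begin{introthm}[cf.\ Section \ref{sec:one-base}]\label{thm:C}
A representation of $G_K$ whose restriction to $G_{K_\infty}$ has finite height is effective, and it is semistable over some $K_T$.
\end{introthm}

The closest earlier results concern finite \emph{$E$-height}, where the cokernel of the linearized Frobenius must be killed by a power of $E(u)$. Kisin \cite{Kis06} proved that effective semistable representations have finite $E$-height. Answering a question of Liu, and following earlier work of Caruso, Gao \cite{Gao23} proved that finite $E$-height implies potential semistability; Poyeton \cite{Poy19} gave another proof. Gee deduced that finite $E$-height for all choices of $\varpi$ implies semistability (cf.\ \cite[\S1.1]{Gao23}, where the study of arbitrary finite height is also proposed). These results start from a representation of $G_K$ and from a Frobenius which degenerates only at $u=\pi$. In Theorem \ref{thm:A} we start from a single number. The Frobenius system given by its automaton may degenerate anywhere, including at $u=0$, and it need not be \'etale.

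\subsection{Application}

The case of finite Galois image in Theorem \ref{thm:B} settles which algebraic numbers are generated by automata.

\begin{introthm}[cf.\ Section \ref{sec:application}]\label{thm:D}
Let $\varpi$ be a base of $K$. An element of $\Cp$ which is algebraic over $\Qb$ is $\varpi$-regular if and only if it lies in some $K_T$.
\end{introthm}

Shadows of algebraic series are regular, so this contains the result of \cite{WY26b} on shadows quoted above, as well as their theorem on bounded supports (cf.\ Remark \ref{rem:shadow}). It also covers regular expansions such as \eqref{eq:example}, whose exponents have unbounded digit sums. We neither use nor reprove their classification of order types.

For a smooth proper variety $Y$ over $K$, the Hodge--Tate decomposition gives a pairing $H^i_{\text{\'et}}(Y_{\overline K},\Q_p)^*\times H^i(Y,\cO_Y)\to\Cp$. We call its values the \textbf{periods of $Y$} in degree $i$.

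\begin{introthm}[cf.\ Section \ref{sec:application}]\label{thm:E}
Let $\varpi$ be a base of $K$.
\begin{enumerate}
\item If $Y$ has semistable reduction over some $K_T$, then all its periods are $\varpi$-regular.
\item Let $p>2$, and let $Y$ be an abelian variety defined over a finite extension of $\Q_p$ contained in $K$. Then $Y$ has semi-abelian reduction over some $K_T$ if and only if its periods in degree $1$ are $\varpi$-regular.
\end{enumerate}
\end{introthm}

\subsection{Organization of the paper}
Section \ref{sec:prelim} constructs the expansions, attaches a Mahler equation to a regular element, and states the results that we need from $p$-adic Hodge theory. Section \ref{sec:rigidity} contains the main step, which derives semistability from a Mahler equation (cf.\ Proposition \ref{prop:rigidity}). Section \ref{sec:normal-form} goes in the other direction and produces automata from Breuil--Kisin modules (cf.\ Proposition \ref{prop:regular}). The five theorems are deduced in Section \ref{sec:main}.

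\subsection*{Declaration of AI usage}
This paper was written by a language model. Its proofs have not been formalized.

\section{Preliminaries}\label{sec:prelim}

From now on we fix a base $\varpi$ of $K$ and put $G_\infty=G_{K_\infty}$.

\subsection{Witt vectors of Hahn series and expansions in a base}

Put $\WW=W(\Lp^\flat)$ and $u=[\varpi]$. The ring $\WW$ consists of the series $y=\sum_{q\in\Q}y_qu^q$ over $\Zb$ whose reduction modulo each power of $p$ has well-ordered support (cf.\ \cite[Section 4]{Ked01b}). Indeed, these series form a strict $p$-ring with residue ring $\Lp^\flat$. The Frobenius is $\varphi(y)=\sum\sigma(y_q)u^{pq}$.

Let $\WW^+$ be the subring of series supported in $[0,\infty)$. Then $\Ainf=W(\Cp^\flat)\cap\WW^+$. The map $\theta\colon\Ainf[1/p]\to\Cp$ sends $u^q$ to $\pi^q$, and its kernel is generated by $E=E(u)$.

Let $\fS=\Zb[[u]]$, let $\cO_\cE$ be the ring of series in $\WW$ supported in $\Z$, and let $\cE=\cO_\cE[1/p]$. For $q\in\Q$, define
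\[
 \pr_q\colon\WW[1/p]\longrightarrow\cE,\qquad y\longmapsto\sum_{n\in\Z}y_{q+n}u^n.
\]
These maps are $\cE$-linear and have no common kernel.

\begin{lemma}\label{lem:expansion}
For $f\in\Cp$, there is a unique $\hat f\in\WW[1/p]$ supported in $(0,e]$ such that $y-\hat f\in E\,\WW^+[1/p]$ for every $y\in\Ainf[1/p]$ with $\theta(y)=f$.
\end{lemma}

\begin{proof}
After multiplying $f$ by a power of $p$, we may take $y\in u\Ainf$. Write $E=u^e+pE_1$. A series $y\in\WW$ supported in $(0,\infty)$ can be split as
\[
 y=y'+u^ey''=y'+Ey''-pE_1y'',
\]
with $y'$ supported in $(0,e]$ and $y''$ in $(0,\infty)$. Repeating this with $E_1y''$, and so on, we obtain $\hat f$ as a $p$-adic limit.

For uniqueness, suppose that $Es$ is supported in $(0,e]$, with $s\in\WW^+\setminus p\WW^+$. The constant term of $s$ is then zero. Hence the reduction $X^e\bar s$ of $Es$ is nonzero and supported in $(e,\infty)$, a contradiction.
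\end{proof}

The coefficients $a_q$ in \eqref{eq:expansion} are by definition those of $\hat f$. Replacing $\varpi$ by the base $\varpi^{1/T}$ of $K_T$ multiplies all exponents by $T$, but it does not change the elements $E(u)$, $\Omega$ and $\hat f$. In particular, a $\varpi^{1/T}$-regular element is $\varpi$-regular.

The following lemma will locate the solutions of several Frobenius equations.

\begin{lemma}\label{lem:devissage}
Let $R$ be a perfect subring of $\Lp^\flat$, and let $\Phi$ be a $\Z_p$-linear endomorphism of $\WW^d$ which preserves $W(R)^d$. If its reduction modulo $p$ satisfies $\bar\Phi^{-1}(R^d)=R^d$, then $\ker\Phi\subseteq W(R)^d$.
\end{lemma}

\begin{proof}
The group $\WW^d/W(R)^d$ is $p$-torsion-free and $p$-adically separated. The map induced on it by $\Phi$ is injective modulo $p$, hence injective.
\end{proof}

\subsection{Regular elements and Mahler equations}

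The \textbf{slices} of $y\in\WW[1/p]$ are the functions $y^{[m]}\colon\ud\mapsto y_{m-\|\ud\|}$ on $\mathbb P$, for $m\in\Z$. Comparing coefficients gives
\begin{equation}\label{eq:slices}
 (uy)^{[m]}=y^{[m-1]},\qquad (\varphi y)^{[pm-i]}=\Lambda_i\bigl(y^{[m]}\bigr)\quad(0\leq i<p).
\end{equation}

\begin{definition}
A representation $\widetilde U$ of $G_\infty$ is of \textbf{Mahler type} if there are a stable lattice $\widetilde U^\circ$ and a $\varphi$-stable $\fS$-submodule $\fN\subseteq\Hom_{G_\infty}(\widetilde U^\circ,\Ainf)$ of finite rank whose elements have no common kernel.
\end{definition}

The next proposition begins with the analogue of Becker's observation that regular power series satisfy Mahler equations \cite{Bec94}.

\begin{proposition}\label{prop:mahler}
If $f$ is $\varpi$-regular, then the $\Q_p$-span of $G_\infty f$ is a quotient of a representation of Mahler type. In particular, it is finite-dimensional.
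\end{proposition}

\begin{proof}
Take $T$ as in Definition \ref{def:regular}, and form slices in the base $\varpi^{1/T}$. Each $\varphi^n\hat f$ has bounded support, so it is a finite sum
\[
 \varphi^n\hat f=\sum_{m\geq1}u^{m/T}\sum_{\ud\in\mathbb P}(\varphi^n\hat f)^{[m]}(\ud)\,u^{-\|\ud\|/T}.
\]
By \eqref{eq:slices}, the inner sums span a finite-dimensional $\Qb$-space as $m$ and $n$ vary. Thus the $\varphi^n\hat f$ lie in a finitely generated $\Qb[u]$-module. Consequently $\Phi(\hat f)=0$ for some $\Phi=\sum_{i=0}^nc_i\varphi^i$, with $c_i\in\Zb[u]$ not all divisible by $p$. We may assume that $\hat f\in\WW$.

The reduction $\bar\Phi$ is a nonzero additive polynomial over $k[X]$, and $\Cp^\flat$ is algebraically closed. By Lemma \ref{lem:devissage}, $\hat f\in W(\Cp^\flat)\cap\WW^+=\Ainf$. For $y$ as in Lemma \ref{lem:expansion}, the quotient $(y-\hat f)/E$ lies in both $W(\Cp^\flat)[1/p]$ and $\WW^+[1/p]$, hence in $\Ainf[1/p]$. Therefore $\theta(\hat f)=f$.

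The kernel of $\Phi$ in $\Ainf$ is a closed, saturated and $G_\infty$-stable $\Z_p$-module. Its reduction modulo $p$ is finite, so it is free of finite rank. Let $\widetilde U^\circ$ be the submodule spanned by $G_\infty\hat f$, and let $\iota\colon\widetilde U^\circ\to\Ainf$ be the inclusion. Since $\Phi\circ\iota=0$, the module $\fN=\sum_{j\geq0}\fS\,\varphi^j\iota$ has finite rank. Hence $\widetilde U^\circ[1/p]$ is of Mahler type, and $\theta$ maps it onto the span of $G_\infty f$.
\end{proof}

\subsection{Period rings and the Kummer tower}

Let $\varepsilon\in\Cp^\flat$ be a compatible system of primitive $p$-power roots of unity, so that $t=\log[\varepsilon]$. Define the Kummer cocycle $c\colon G_K\to\Z_p$ by $g(\varpi)=\varepsilon^{c(g)}\varpi$. The subgroup $\chi(G_\infty)$ of $\Z_p^\times$ is open (cf.\ \cite[\S1.1]{Poy19}). The field $K_\Q=\bigcup_TK_T$ is a Galois pro-prime-to-$p$ extension of $K_\infty$, so $\chi(G_{K_\Q})$ is open as well.

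We refer to \cite{Ber02,GP21} for the following rings. Let $\Bt=W(\Cp^\flat)[1/p]$, and let $\B\subset\Bt$ be the completed maximal unramified extension of $\cE$. Let $\Bt^\dagger$ be the set of elements $\sum p^n[x_n]\in\Bt$ for which the valuation of $x_n$ is bounded below by an affine function of $n$. Put $\B^\dagger=\B\cap\Bt^\dagger$ and $\cE^\dagger=\cE\cap\Bt^\dagger$. All of these are fields. The support of $[x_n]$ is bounded below by the $X$-adic valuation of $x_n$, whence
\begin{equation}\label{eq:pr-dagger}
 \pr_q(\Bt^\dagger)\subseteq\cE^\dagger\qquad(q\in\Q).
\end{equation}

Let $\cO$ be the ring of analytic functions on the disc $|u|<1$ over $\Qb$, and let $\cR\supset\cO$ be the Robba ring. Put
\[
 \partial=u\frac d{du},\qquad\lambda=\prod_{n\geq0}\varphi^n\bigl(E(u)/E(0)\bigr)\in\cO.
\]
The domain $\Bt^\dagger_{\log}=\Bt^\dagger_{\mathrm{rig}}[\log u]$ carries commuting actions of $\varphi$ and $G_K$, and it contains $\Bt^\dagger$ and $\cR$. Its subring $\Bt^+_{\log}$ embeds into $\Bst^+\subset\BdR^+$ and contains $\Ainf$, $\cO$, $\log u$ and $t/\lambda$. An element of $\Bt^\dagger_{\mathrm{rig}}$ is determined by its image in the Banach algebra $\Bt^I$, for any one compact interval $I$ of radii close enough to $1$.

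We shall use the following four results.

\begin{theorem}[{Fontaine \cite[A.1.2]{Fon90}}]\label{thm:fontaine}
For a representation $U$ of $G_\infty$, the $\cE$-space $\Hom_{G_\infty}(U,\B)$ has dimension $\dim U$. For $A\in\GL_d(\cO_\cE)$, the solutions of $\varphi(y)=Ay$ in $\Bt^d$ lie in $\B^d$ and form a $\Q_p$-space of dimension $d$.
\end{theorem}

\begin{theorem}[{Gao--Poyeton \cite[\S6]{GP21}; Gao \cite[\S4]{Gao23}, Poyeton \cite[\S2]{Poy19}}]\label{thm:gp}
Let $V$ be a representation of $G_K$. Put $D^\dagger(V)=(\B^\dagger\otimes V)^{G_\infty}$ and $D_{\mathrm{rig}}=\cR\otimes_{\cE^\dagger}D^\dagger(V)$.
\begin{enumerate}
\item One has $\B^\dagger\otimes_{\cE^\dagger}D^\dagger(V)=\B^\dagger\otimes V$.
\item There is a connection $\nabla\colon D_{\mathrm{rig}}\to\lambda^{-1}D_{\mathrm{rig}}$ over $\partial$, with $\nabla\varphi=p\varphi\nabla$, which has the following property. Let $x\in D_{\mathrm{rig}}$, and let $I$ be close enough to $1$. For $g\in G_{K(\mu_{p^\infty})}$, the element $g(x)\in\Bt^I\otimes V$ is a locally analytic function of $c(g)$, with derivative $t\nabla x$ at $0$.
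\end{enumerate}
\end{theorem}

Up to a constant, $\lambda\nabla$ is the operator $N_\nabla$ of these references.

\begin{theorem}[{Berger \cite[Proposition 3.4 and \S3.2]{Ber02}}]\label{thm:berger}
For a $p$-adic field $L$ and a representation $V$ of $G_L$,
\[
 (\Bt^\dagger_{\log}[1/t]\otimes V)^{G_L}=(\Bt^+_{\log}[1/t]\otimes V)^{G_L}=D_{\mathrm{st}}(V).
\]
\end{theorem}

The completion of $\fS[1/p]$ at $(E)$ is the subring $K[[u-\pi]]$ of $\BdR^+$.

\begin{theorem}[{Kisin \cite[\S1.2, 1.3.15, 2.1.5]{Kis06}}]\label{thm:kisin}
Let $V$ be an effective semistable representation of $G_K$. There are a column $m=(m_1,\dots,m_d)$ of $G_\infty$-maps $V\to\Ainf[1/p]$ and a matrix $A\in M_d(\fS)\cap\GL_d(\cO_\cE)$ with $\varphi(m)=Am$, such that every $G_K$-map $V\to\BdR$ is a $K((u-\pi))$-linear combination of the $m_i$.
\end{theorem}

Here $m$ is a basis of the Breuil--Kisin module $\mathfrak M$ of $V$. The last assertion expresses Kisin's comparison: $\mathfrak M$ and $\Hom_{G_K}(V,\Bst)$ span the same module over $\cO[1/\lambda,\log u]$, and this ring maps into $K((u-\pi))$.

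\section{Mahler type and semistability}\label{sec:rigidity}

By Proposition \ref{prop:mahler}, an automaton for a period $f$ controls the $G_\infty$-stable subspace of $V_K(f)$ generated by $f$. This section shows that such partial information already forces semistability.

\begin{proposition}\label{prop:rigidity}
Let $V$ be a representation of $G_K$, and let $U\subseteq V$ be a $G_\infty$-stable subspace which is a quotient of a representation of Mahler type. Then, for some $T\geq1$, the span of $G_{K_T}U$ is an effective semistable representation of $G_{K_T}$.
\end{proposition}

\begin{remark}
The strategy is as follows. The Galois action gives a connection near the boundary of the unit disc, whereas the Mahler equation is defined on the whole disc. In Section \ref{sec:meromorphic} we show that Frobenius carries such boundary data to the centre, and that a connection with a meromorphic Frobenius structure has a full set of solutions. In Section \ref{sec:model} we extract from the Mahler equation a meromorphic model of $D^\dagger(U)$. In Section \ref{sec:horizontal} we enlarge this model until it is stable under $\nabla$, and we show that its horizontal sections are semistable invariants of $V$.
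\end{remark}

\subsection{Meromorphic Frobenius modules}\label{sec:meromorphic}

Put $\cM=\Frac\cO$ and $\cF=\Frac\cR$. A \textbf{$\varphi$-module over $\cM$} is a finite-dimensional $\cM$-space $P$ with a semilinear map $\varphi$ whose image spans $P$. Its $\varphi$-stable subspaces, its dual and its exterior powers are again $\varphi$-modules. We write $|\cdot|_\rho$ for the Gauss norm of radius $\rho$, so that $|\varphi(x)|_\rho=|x|_{\rho^p}$.

\begin{lemma}\label{lem:descent}
Let $P$ be a $\varphi$-module over $\cM$. Every $\varphi$-stable $\cF$-subspace of $\cF\otimes_\cM P$ is defined over $\cM$.
\end{lemma}

\begin{proof}
Passing to an exterior power, we may assume that the subspace is a line. Choose a basis of $P$, let $A\in\GL_n(\cM)$ be the matrix of $\varphi$, and let the line be spanned by a vector $v\in\cF^n$ with one coordinate equal to $1$. Then $\varphi(v)$ is proportional to $A^{-1}v$.

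Let $\cF_\rho$ be the fraction field of the ring of analytic functions on $\rho\leq|u|<1$. The elements $1,u,\dots,u^{p-1}$ form a basis of $\cF_\rho$ over $\varphi(\cF_{\rho^p})$, and also of $\cF$ over $\varphi(\cF)$. Hence an element $x\in\cF$ with $\varphi(x)\in\cF_\rho$ lies in $\cF_{\rho^p}$. If $v\in\cF_\rho^n$, then $\varphi(v)\in\cF_\rho^n$, because $\varphi(v)$ is proportional to $A^{-1}v$ and has a coordinate equal to $1$. So $v\in\cF_{\rho^p}^n$. By induction, $v$ is meromorphic on the punctured disc $0<|u|<1$.

Since $\Qb$ is discretely valued, every divisor on the punctured disc is principal \cite{Laz62}. We may therefore rescale $v$ so that its coordinates are analytic there and have no common zero. Write $\varphi(v)=\kappa A^{-1}v$, and choose $\rho_0$ such that $A$ and $A^{-1}$ have no pole in $0<|u|\leq\rho_0$. The function $\kappa$ has neither zeros nor poles in this region, so $|\kappa|_\rho$ is a constant times a power of $\rho$. Hence there is an integer $b\geq0$ with
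\[
 |v|_{\rho^p}\leq\rho^{-b}|v|_\rho\qquad(0<\rho\leq\rho_0).
\]
Iterating, we get $|v|_r\leq r^{-b}|v|_{\rho_0}$ for $r=\rho_0^{p^j}$ and all $j\geq0$. Thus $u^bv\in\cO^n$.
\end{proof}

\begin{corollary}\label{cor:injective}
Let $\mathcal V$ be an $\cF$-space with a semilinear map $\varphi$, and let $P\subseteq\mathcal V$ be a $\varphi$-module over $\cM$. Then $\cF\otimes_\cM P\to\mathcal V$ is injective.
\end{corollary}

\begin{proof}
The kernel is $\varphi$-stable and meets $P$ trivially.
\end{proof}

The next lemma is a version of Dwork's trick. Its first step is the argument used by Sch\"afke and Singer \cite{SS19} for Mahler systems over $\mathbf C$.

\begin{lemma}\label{lem:dwork}
Let $P$ be a $\varphi$-module over $\cM$ with a connection $\nabla$ over $\partial$ such that $\nabla\varphi=p\varphi\nabla$. For some $T\geq1$, the $\cM(u^{1/T})$-space $\cM(u^{1/T})\otimes_\cM P$ has a basis whose $\Qb$-span $Z$ satisfies $\varphi(Z)=Z$ and $\nabla(Z)\subseteq Z$, with $\nabla$ nilpotent on $Z$.
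\end{lemma}

\begin{proof}
We use the formal theory of differential modules (cf.\ \cite[Chapter 7]{Ked10}). The differential module $\Qb((u))\otimes P$ is isomorphic to its pullback by $\varphi$. Pullback multiplies formal slopes by $p$, so the module is regular singular.

Extend $\sigma$ to an algebraic closure of $\Qb$. The finite set of exponents modulo $\Z$ is mapped onto itself by $\alpha\mapsto p\sigma(\alpha)$. Thus each exponent satisfies $p^n\sigma^n(\alpha)-\alpha=m$ for some $n\geq1$ and $m\in\Z$. The element $\beta=\alpha-m/(p^n-1)$ satisfies $p^n\sigma^n(\beta)=\beta$, and comparing valuations gives $\beta=0$. So the exponents are rational.

Let $T$ be a common denominator of the exponents. Then $\Qb((u^{1/T}))\otimes P$ has a basis in which the matrix of $\nabla$ is constant and nilpotent. The $\Qb$-span $Z$ of this basis is the set of vectors killed by a power of $\nabla$, so $\varphi(Z)=Z$. It remains to show that the basis is meromorphic on the disc. To simplify the notation, we rename $u^{1/T}$ as $u$.

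Let $Y$ be the matrix of this basis in a basis of $P$. Then $A\varphi(Y)=YC$, where $A$ has entries in $\cM$ and $C$ is constant and invertible. The entries of $Y$ therefore form a vector $x$ over $\Qb((u))$ which satisfies
\[
 x=u^{-a}g^{-1}A'\varphi(x),
\]
where $a\geq0$, $g\in\cO$, $g(0)=1$, and $A'$ has entries in $\cO$. Multiplying $x$ by $\prod_{n\geq0}\varphi^n(g)\in\cO$, we may assume that $g=1$. Put $\Psi=u^{-a}A'\varphi$, and fix an integer $N>a/(p-1)$. Write $x=x_0+x_1$, where $x_0$ consists of Laurent polynomials and $x_1$ is divisible by $u^N$. The vector $b=x_1-\Psi x_1=\Psi x_0-x_0$ has entries in $u^N\cO$, and $x_1=\sum_{n\geq0}\Psi^nb$ for the $u$-adic topology. For every $\rho<1$,
\[
 |\Psi^nb|_\rho\leq|A'|_\rho^n\,\rho^{(N-\frac a{p-1})(p^n-1)}\,|b|_\rho\longrightarrow0.
\]
Hence $x_1$ has entries in $\cO$.
\end{proof}

\subsection{From Mahler type to a meromorphic model}\label{sec:model}

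For the rest of Section \ref{sec:rigidity}, $U\subseteq V$ are as in Proposition \ref{prop:rigidity}. We work inside $\widetilde\cF\otimes V$, where $\widetilde\cF=\Frac\Bt^\dagger_{\log}$. By Theorem \ref{thm:gp}, a basis of $D^\dagger(V)$ is a basis of this space over $\widetilde\cF$. Put
\[
 \cA=\{x/g\colon x\in\Bt^+_{\log},\ g\in\cO\setminus\{0\}\}\subset\widetilde\cF.
\]
This ring contains $\Ainf$, $\log u$ and all the fields $\cM(u^{1/T})$.

\begin{lemma}\label{lem:model}
There is a $\varphi$-module $P\subseteq\cF\otimes D^\dagger(V)$ over $\cM$ such that $U\subseteq\cA P$.
\end{lemma}

\begin{proof}
Let $\widetilde U\to U$ be a surjection from a representation of Mahler type, with associated data $\widetilde U^\circ$ and $\fN$.

\emph{Step 1: the \'etale part of $\fN$.} We claim that
\begin{equation}\label{eq:etale-part}
 \Hom_{G_\infty}(\widetilde U,\B)\subseteq\cE\,\varphi^n(\fN)\qquad\text{for all }n\geq0.
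\end{equation}
Consider the decreasing sequence $N_n=\cO_\cE\,\varphi^n(\fN)$ of submodules of $\Hom(\widetilde U^\circ,W(\Cp^\flat))$, and let $N_\infty$ be its intersection. The module $N_0$ has finite rank and is $p$-adically separated, so it is finite free over the complete discrete valuation ring $\cO_\cE$. For each $r$, the images of the $N_n$ in the finite length module $N_0/p^rN_0$ stabilize, and by the Mittag-Leffler argument the stable image is that of $N_\infty$. In other words,
\begin{equation}\label{eq:chevalley}
 N_n\subseteq N_\infty+p^rN_0\qquad\text{for }n\text{ large}.
\end{equation}
It follows that $N_\infty\subseteq N_{n+1}\subseteq\cO_\cE\,\varphi(N_\infty)+p^rN_0$ for every $r$, so $N_\infty=\cO_\cE\,\varphi(N_\infty)$. A basis $\nu=(\nu_1,\dots,\nu_s)$ of $N_\infty$ therefore satisfies $\varphi(\nu)=A\nu$ with $A\in\GL_s(\cO_\cE)$.

Suppose that $x\in\widetilde U^\circ$ and $\nu(x)=0$. For $m\in\fN$, \eqref{eq:chevalley} shows that $\varphi^n(m(x))$ tends to $0$ $p$-adically. As $\varphi$ is an isometry, $m(x)=0$, and so $x=0$. Thus $\nu$ embeds $\widetilde U$ into the space of solutions of $\varphi(y)=Ay$. By Theorem \ref{thm:fontaine}, the $\nu_i$ take values in $\B$, and $s\geq\dim\widetilde U$. They therefore span $\Hom_{G_\infty}(\widetilde U,\B)$, which proves \eqref{eq:etale-part}.

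\emph{Step 2: overconvergent coefficients.} Since $\B^\dagger$ is a field, the equality in Theorem \ref{thm:gp}(1) passes to $G_\infty$-subrepresentations and to their duals. So $D^\dagger(U)$ and
\[
 D^*=\Hom_{G_\infty}(U,\B^\dagger)\subseteq\Hom_{G_\infty}(\widetilde U,\B^\dagger)
\]
are dual $\cE^\dagger$-spaces of dimension $\dim U$. Let $\delta\in D^*$. By \eqref{eq:etale-part}, $\delta=\sum_ic_im_i$ with $c_i\in\cE$ and $m_i\in\varphi^n(\fN)$. This equality is equivalent to the linear system
\[
 \pr_q(\delta(x))=\sum_ic_i\pr_q(m_i(x))\qquad(x\in\widetilde U,\ q\in\Q)
\]
in the unknowns $c_i$. By \eqref{eq:pr-dagger}, the system has coefficients in the subfield $\cE^\dagger$ of $\cE$, so it has a solution in $\cE^\dagger$. Hence $D^*\subseteq\cE^\dagger\varphi^n(\fN)$ for all $n$.

\emph{Step 3: descent to $\cM$.} The finite-dimensional spaces $\cM\varphi^n(\fN)\subseteq\Hom(\widetilde U,\cA)$ decrease with $n$, so they stabilize at a $\varphi$-module $P_0$. By Corollary \ref{cor:injective} and Step 2, $\cF D^*$ is a $\varphi$-stable subspace of $\cF P_0=\cF\otimes_\cM P_0$. By Lemma \ref{lem:descent}, it is spanned by a $\varphi$-submodule $Q\subseteq P_0$. A basis $(\delta_i)$ of $Q$ consists of maps $U\to\cA$. The dual basis $(x_i)$ of $\cF\otimes D^\dagger(U)$ spans a $\varphi$-module $P$ over $\cM$, and every $x\in U$ equals $\sum_i\delta_i(x)x_i\in\cA P$.
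\end{proof}

\subsection{From horizontal sections to semistable invariants}\label{sec:horizontal}

We extend $\nabla$ to $\cF(u^{1/T})[\log u]\otimes D^\dagger(V)$ by the Leibniz rule, with $\partial\log u=1$.

\begin{lemma}\label{lem:horizontal}
There are an integer $T\geq1$ and vectors $z_1,\dots,z_s\in(\Bt^\dagger_{\log}[1/t]\otimes V)^{G_{K_T}}$, linearly independent over $\widetilde\cF$, such that $U\subseteq\sum_j\cA z_j$.
\end{lemma}

\begin{proof}
Let $P$ be as in Lemma \ref{lem:model}. By the Leibniz rule and the relation $\nabla\varphi=p\varphi\nabla$, the space $P+\nabla P$ is again a $\varphi$-module over $\cM$. By Corollary \ref{cor:injective}, all $\varphi$-modules in $\cF\otimes D^\dagger(V)$ have dimension at most $\dim V$. After finitely many enlargements, we may therefore assume that $\nabla P\subseteq P$.

Take $T$ and $Z$ as in Lemma \ref{lem:dwork}, choose a basis $\zeta_1,\dots,\zeta_s$ of $Z$, and put
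\[
 z_j=\sum_{i\geq0}\frac{(-\log u)^i}{i!}\nabla^i\zeta_j.
\]
These sums are finite, $\nabla z_j=0$, and $\sum_j\cA z_j=\cA P\supseteq U$. By Corollary \ref{cor:injective}, a basis of $P$ extends to a basis of $\cF\otimes D^\dagger(V)$. Hence the $z_j$ are linearly independent over $\widetilde\cF$.

\emph{Poles.} Fix a basis of $D^\dagger(V)$. Choose an annulus $\rho\leq|u|<1$ on which the matrix of $\varphi$, its inverse and the matrix of $\lambda\nabla$ are analytic, and above which the coordinates of the $\zeta_j$ are meromorphic functions of $u^{1/T}$. For a value $\alpha$ of $u^{1/T}$ above this annulus, let $n(\alpha)\geq0$ be the largest order of a pole at $\alpha$ of an element of $Z$.

If $\lambda$ does not vanish at $\alpha$, then $\nabla$ increases the order of any pole at $\alpha$. Since $\nabla Z\subseteq Z$, we get $n(\alpha)=0$. Since $\varphi(Z)=Z$, we also have $n(\alpha)=n(\sigma^{-1}(\alpha^p))$ whenever both sides are defined. So $n$ is bounded by its maximum $h$ over the closed annulus $\rho\leq|u|\leq\rho^{1/p}$, which contains only finitely many poles. Consequently
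\[
 z_j\in\lambda^{-h}\cR[u^{1/T},\log u]\otimes D^\dagger(V)\subseteq\Bt^\dagger_{\log}[1/t]\otimes V.
\]

\emph{Invariance.} The last formula shows that $G_{K_\Q}$ fixes $z_j$. Choose an interval $I$ close to $1$ on which $\lambda$ is invertible. For $g\in G_{K_T(\mu_{p^\infty})}$ we have
\[
 g(u^{1/T})=[\varepsilon]^{c(g)/T}u^{1/T},\qquad g(\log u)=\log u+c(g)t.
\]
These are locally analytic functions of $c(g)$, and their derivatives at $0$ are given by $t\partial$. By Theorem \ref{thm:gp}(2) for the trivial representation, the same holds for elements of $\cR[1/\lambda]$. Applying that theorem to $V$ and using the Leibniz rule, we find that $g(z_j)\in\Bt^I[\log u]\otimes V$ is a locally analytic function of $c(g)$, with derivative $t\nabla z_j=0$ at $0$. By translation the derivative vanishes everywhere, so the function is locally constant.

Thus the $z_j$ are fixed by $G_{K_{T'}(\mu_{p^\infty})}$ for some multiple $T'$ of $T$. Together with $G_{K_\Q}$, this group generates $G_{K_{T'}}\cap\chi^{-1}(\chi(G_{K_\Q}))$. The latter is an open subgroup containing $G_{K_\Q}$, so it contains $G_{K_{T''}}$ for some $T''$.
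\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigidity}]
Take $T$ and $z_1,\dots,z_s$ as in Lemma \ref{lem:horizontal}. Put $L=K_T$, and let $V'$ be the span of $G_LU$. The field $\cC=\Frac\Bt^+_{\log}$ contains $\cA$ and is a subfield of both $\widetilde\cF$ and $\Frac\Bst\subset\BdR$. In particular, $\cC^{G_L}=\Qb$. By Theorem \ref{thm:berger}, the $z_j$ lie in $D_{\mathrm{st}}(V|_{G_L})\subset\cC\otimes V$.

The space $\bigoplus_j\cC z_j$ is $G_L$-stable and contains $U$, so it contains $\cC\otimes V'$. Consider the basis of $\cC\otimes V'$ which is in reduced echelon form with respect to the $z_j$. Being unique, it is fixed by $G_L$, and so it consists of $\Qb$-linear combinations of the $z_j$. These vectors lie in $D_{\mathrm{st}}(V|_{G_L})\cap(\cC\otimes V')=D_{\mathrm{st}}(V')$. Hence $V'$ is semistable.

Let $b_j\colon V'\to\cC$ be the coordinates with respect to the $z_j$. They are $G_L$-equivariant, and $b_j(U)\subseteq\cA$. A nonzero $g\in\cO$ has no zero in some punctured neighbourhood of $0$, and the same neighbourhood works for all its twists by powers of $\sigma$. Therefore $\theta(\varphi^ng)\neq0$ for $n$ large. So, for some $n$, all the maps $\beta_j=\varphi^n\circ b_j$ send $U$ into $\BdR^+$. By equivariance they send $V'$ into $\BdR^+$.

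The matrix of the $b_j$ on a basis of $V'$ has rank $\dim V'$, and hence so does that of the $\beta_j$. Thus some of the $\beta_j$ form a $\BdR$-basis of $\Hom(V',\BdR)$. The coordinates of a $G_L$-map $V'\to\BdR$ in this basis lie in $\BdR^{G_L}=L$. So every such map takes values in $\BdR^+$, which means that the weights of $V'$ are nonnegative.
\end{proof}

\section{Polynomial Frobenius systems and automata}\label{sec:normal-form}

We now construct automata. The goal of this section is the following proposition.

\begin{proposition}\label{prop:regular}
Let $A\in M_d(\fS)\cap\GL_d(\cO_\cE)$, and let $y=(y_1,\dots,y_d)\in\Ainf[1/p]^d$ satisfy $\varphi(y)=Ay$. If $x\in\Ainf[1/p]\cap\sum_i\cE y_i$, then $\theta(x)$ is $\varpi$-regular.
\end{proposition}

We first make the system polynomial in $u^{-1}$. Modulo $p$, this is the canonical extension of Katz and Gabber \cite{Kat86}. The point is that it can be lifted by a change of basis with a pole of finite order at $u=0$.

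\begin{lemma}\label{lem:normal-form}
After replacing $\varpi$ by $\varpi^{1/T}$ for a suitable $T$, there is $S\in\GL_d(\fS[1/u])$ such that $B=\varphi(S)AS^{-1}$ has entries in $\Zb[u^{-1}]$ and is upper unitriangular modulo $p$.
\end{lemma}

\begin{proof}
The reduction $\bar A$ corresponds to an $\mathbf F_p$-representation of the Galois group of $k((X))$. Over a suitable tame extension $k((X^{1/T}))$, its image is a $p$-group, so it is a successive extension of trivial representations. After changing the base, we can thus make $\bar A$ upper unitriangular by a change of basis over $k((X))$.

For $i<j$, the elementary change of basis with entry $a$ in position $(i,j)$ adds $a^p-a$ to the $(i,j)$ entry of $\bar A$. Apart from this, it alters only entries farther from the diagonal. The map $\varphi-1$ is bijective on $k((X))/k[X^{-1}]\cong Xk[[X]]$. By induction on $j-i$, we can therefore bring all the entries into $k[X^{-1}]$. Every element of $\GL_d(k((X)))$ is a product of elementary and diagonal matrices, so it lifts to $\GL_d(\fS[1/u])$. We may thus assume that $A\in M_d(\fS[1/u])$ and that $\bar A$ is upper unitriangular over $k[X^{-1}]$.

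Let $\cO^-$ be the $p$-adic completion of $\Zb[u^{-1}]$. Suppose that $A\in M_d(\cO^-)+p^nC$ with $n\geq1$ and $C\in M_d(\cO_\cE)$. The change of basis $1+p^nH$, with $H\in M_d(\fS)$, replaces $\bar C$ by $\bar C+\varphi(\bar H)\bar A-\bar A\bar H$. On $M_d(k((X))/k[X^{-1}])$, the map $\bar H\mapsto\varphi(\bar H)\bar A-\bar A\bar H$ respects the filtration by $j-i$ and induces $\varphi-1$ on the graded pieces. It is therefore bijective, and we can choose $H$ so that the new matrix lies in $M_d(\cO^-+p^{n+1}\cO_\cE)$.

The product of these changes of basis converges in $\GL_d(\fS)$. The resulting matrix $B$ has entries in $\cO^-\cap\fS[1/u]=\Zb[u^{-1}]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
We may change the base as in Lemma \ref{lem:normal-form}, and we may assume that $y\in\Ainf^d$. The vector $z=Sy$ satisfies $\varphi(z)=Bz$, and its support is bounded below.

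Let $R\subset\Lp^\flat$ be the perfect ring of series supported in $\Z[1/p]\cap(-\infty,0]$. Then $W(R)$ is the ring of series in $\WW$ supported in the same set. The map $\varphi-1$ is surjective on $R$: it is surjective on $k$, and a series $a$ with negative support is the image of $\sum_{n\geq1}a^{1/p^n}$. Its kernel in $\Lp^\flat$ is $\mathbf F_p\subset R$. Hence $\xi^p-\xi\in R$ implies $\xi\in R$. As $\bar B$ is unitriangular over $R$, Lemma \ref{lem:devissage} applies to $\Phi=\varphi-B$ and gives $z\in W(R)^d$.

So the $z_i$ are supported in a bounded subset of $\Z[1/p]$, and only finitely many of their slices are nonzero. Let $\Sigma$ be the span of these slices. By \eqref{eq:slices} and the equation $\varphi(z)=Bz$, the finite-dimensional space $\Sigma$ is stable under $\Lambda_0,\dots,\Lambda_{p-1}$.

Put $f=\theta(x)$. Let $\psi$ be a finite $\Qb$-linear combination of maps $\pr_q$ with $-1<q\leq0$, and suppose that $\psi(z_i)=0$ for all $i$. We claim that $\psi(\hat f)=0$. Since $x\in\sum_i\cE z_i$, we have $\psi(x)=0$. By Lemma \ref{lem:expansion}, it follows that $\psi(\hat f)\in E\,\fS[1/p]$. On the other hand, $\psi(\hat f)$ is a $\Qb$-linear combination of $u,\dots,u^e$. As $\pi,\dots,\pi^e$ are linearly independent over $\Qb$, the claim follows.

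Taking $\psi=\pr_q$ with $q\notin\Z[1/p]$, we see that $\hat f$ is supported in $\Z[1/p]$. Next, $\pr_{-\|\ud\|}(w)=\sum_mw^{[m]}(\ud)u^m$ for every $w\in\WW[1/p]$. So the claim shows that every finite linear combination of evaluations $F\mapsto F(\ud)$ which vanishes on $\Sigma$ also vanishes on the slices of $\hat f$. Since $\Sigma$ is finite-dimensional, these slices lie in $\Sigma$. Hence $f$ is regular.
\end{proof}

\section{Main theorems and their application}\label{sec:main}

\subsection{Periods in one base}\label{sec:one-base}

Both $t$ and $E$ are uniformizers of $\BdR^+$. So $\Omega\neq0$, and $g(\Omega)=\chi(g)\Omega$ for $g\in G_\infty$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose that $\Omega^hf$ is regular. Put $V=V_K(f)\otimes\Q_pt^h$, and let $U\subseteq V$ be the span of $G_\infty(f\otimes t^h)$. Then $U$ is isomorphic to the span of $G_\infty(\Omega^hf)$. By Propositions \ref{prop:mahler} and \ref{prop:rigidity}, the span of $G_{K_T}U$ is effective and semistable for some $T$. This span is $V_{K_T}(f)\otimes\Q_pt^h$, so $V_{K_T}(f)$ is semistable with weights at least $-h$.

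For the converse, we replace $\varpi$ by $\varpi^{1/T}$ and assume that $V=V_K(f)\otimes\Q_pt^h$ is effective and semistable. Since $V_K(f)$ is de Rham, its inclusion into $\Cp$ lifts to a $G_K$-map $\eta\colon V_K(f)\to\BdR^+$. We apply Theorem \ref{thm:kisin} to the map $w\otimes t^h\mapsto t^h\eta(w)$ and put $y_i=m_i(f\otimes t^h)$. This gives
\[
 (t/E)^h\,\eta(f)=\sum_ic_iy_i,\qquad c_i\in K((u-\pi)).
\]
Choose $c_i'\in\Qb[u,1/E]$ congruent to $c_i$ modulo $E\,K[[u-\pi]]$, and put $x=\sum_ic_i'y_i$. Then $x$ lies in $\Ainf[1/p,1/E]\cap\BdR^+=\Ainf[1/p]$, and $\theta(x)=\Omega^hf$. By Proposition \ref{prop:regular}, this element is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $V$ be the representation. Let $m=(m_1,\dots,m_n)$ generate a $\varphi$-stable $\fS$-module which spans $\Hom_{G_\infty}(V,\B)$. We may assume that the $m_i$ send a stable lattice into $W(\Cp^\flat)$. We have $\varphi(m)=Am$ with $A\in M_n(\fS)$. If a vector $\xi$ over $\Lp^\flat$ has a coordinate of negative valuation, then so does $\varphi(\xi)-\bar A\xi$. Lemma \ref{lem:devissage}, applied to the valuation ring of $\Lp^\flat$, shows that the $m_i$ send the lattice into $\Ainf$. Thus $V$ is of Mahler type, and Proposition \ref{prop:rigidity} applies with $U=V$.
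\end{proof}

\begin{example}\label{ex:height-two}
Let $K=\Qb$ and $\pi=p$. The series $y=u^{1/(p^2-1)}\prod_{j\geq1}(1-pu^{-1/p^{2j}})$, expanded formally, lies in $\Ainf$ and satisfies $\varphi^2(y)=(u-p)y$. So $(y,\varphi y)$ solves the system with matrix $\left(\begin{smallmatrix}0&1\\E&0\end{smallmatrix}\right)$. By \cite[\S2.2]{Kis06}, this matrix defines the Breuil--Kisin module $\mathfrak M$ of a formal group of height $2$, up to isogeny. The identification of $(\varphi^*\mathfrak M/E)[1/p]$ with the filtered module of this group \cite[\S1.2]{Kis06} shows that $\theta(\varphi y)$ is one of its periods. This is the number \eqref{eq:example}.
\end{example}

\subsection{Two independent bases}\label{sec:two-bases}

It remains to show that an element which is regular in two independent bases is a period.

\begin{lemma}\label{lem:two-subgroups}
Let $G=G_L$ for a $p$-adic field $L$, and let $H,H'$ be closed subgroups such that $H'H$ is open in $G$. Let $f\in\Cp$. If $Hf$ and $H'f$ span finite-dimensional $\Q_p$-spaces, then so does $Gf$.
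\end{lemma}

\begin{proof}
Let $U$ and $U'$ be the two spans, and choose a basis $h_1f,\dots,h_rf$ of $U$ with $h_i\in H$. By continuity, there is an open subgroup $N\subseteq H$ such that $h_1a_1f,\dots,h_ra_rf$ is still a basis for all $a_1,\dots,a_r\in N$. The open set $H'H$ is a finite disjoint union of closed double cosets $H'hN$, so $H'N$ is open. Hence
\[
 \mathcal U=\{g\in G\colon h_i^{-1}gh_i\in H'N\text{ for all }i\}
\]
is a neighbourhood of $1$. For $g\in\mathcal U$, write $h_i^{-1}gh_i=b_ia_i^{-1}$ with $b_i\in H'$ and $a_i\in N$. Then $g(h_ia_if)=h_ib_if\in h_iU'$. Therefore $gf\in gU\subseteq\sum_ih_iU'$, and this last space does not depend on $g$. Finitely many left translates of $\mathcal U$ cover $G$, so the lemma follows.
\end{proof}

\begin{lemma}\label{lem:kummer}
Let $\varpi,\varpi'$ be independent bases of $K,K'$, put $G=G_{KK'}$, and let $H,H'$ be the stabilizers of $\varpi,\varpi'$ in $G$. Then $H'H$ is open in $G$.
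\end{lemma}

\begin{proof}
Let $c,c'$ be the two Kummer cocycles. The group $G$ acts on $\Q_p$ by $g\cdot x=\chi(g)x+c(g)$, and $H$ is the stabilizer of $0$. Hence $H'H=c^{-1}(c(H'))$, and it suffices to prove that the orbit $c(H')=H'\cdot0$ is open. Recall that $\chi(H')$ is open.

If some element of $H'$ acts as a nonzero translation, then $H'$ contains the translations by an open subgroup of $\Z_p$, and the orbit is open. Otherwise, $H'$ acts through its abelian quotient $\chi(H')$. It then fixes the unique fixed point $x_0$ of any of its elements with $\chi\neq1$. So $c=(1-\chi)x_0$ on $H'$, and the orbit is open unless $x_0=0$.

Suppose then that $c$ vanishes on $H'$. On $\ker\chi$, both $c$ and $c'$ are continuous homomorphisms to $\Z_p$, and $c$ vanishes on the kernel of $c'$. So $c=rc'$ on $\ker\chi$ for some $r\in\Q_p$. The cocycle $c-rc'$ vanishes on $H'$ and on $\ker\chi$, hence on the open subgroup $G_L$ which they generate. By Kummer theory, the valuation of $L$ induces a linear form on $H^1(G_L,\Q_p(1))$. Applying it gives $r=v_p(\pi)/v_p(\pi')$, say $r=a/b$ with positive integers $a,b$.

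Now $\varpi^b\varpi'^{-a}$ is fixed by $G_L$, so it is a compatible system of $p$-power roots in $L^\times$. Such a system consists of Teichm\"uller representatives. Thus $\varpi^b\varpi'^{-a}$ lies in the torsion group $k^\times$, which contradicts independence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Assume (1). By Proposition \ref{prop:mahler}, the orbits of $f$ under the stabilizers of $\varpi$ and of $\varpi'$ span finite-dimensional spaces. By Lemmas \ref{lem:two-subgroups} and \ref{lem:kummer}, the same is true of its orbit under $G_{KK'}$. This group has finite index in $G_{\Qb}$, so $f$ is a period. Theorem \ref{thm:B}, applied in each base with $h=0$, gives (2). The same theorem gives the converse implication.

Finally, let $f$ be an effective period. By the $p$-adic monodromy theorem \cite{Ber02,Ked04}, it is semistable over some $p$-adic field $K$. It is then regular in every base of $K$, and in particular in two independent ones.
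\end{proof}

\begin{remark}
Neither the second base nor the effectivity can be dropped from Theorem \ref{thm:A}. For $g\in G_K$, one has
\[
 g(\Omega^{-1})=\chi(g)^{-1}\bigl(\Omega^{-1}+c(g)\,\pi E'(\pi)\bigr).
\]
So $\Omega^{-1}$ is a transcendental period with weights $0$ and $-1$, and it is not regular. On the other hand, $\Omega$ is regular by Theorem \ref{thm:B} with $f=h=1$. It is not a period, because its conjugates $(\Omega^{-1}+c(g)\pi E'(\pi))^{-1}$, $g\in\ker\chi$, are linearly independent for distinct values of $c(g)$.
\end{remark}

\subsection{Algebraic numbers and semistable reduction}\label{sec:application}

\begin{proof}[Proof of Theorem \ref{thm:D}]
An algebraic element $f$ is an effective period, and $V_{K_T}(f)$ has finite image. The residue field of $K_T$ is algebraically closed, so such a representation is semistable only if it is trivial, that is, only if $f\in K_T$. The result follows from Theorem \ref{thm:B}.
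\end{proof}

\begin{remark}\label{rem:shadow}
Fix integers $c,M,N$. Consider the functions on $\mathbb P$ which vanish when the digit sum exceeds $c$, and which are unchanged when $N$ zeros are inserted into a run of at least $M$ zeros. They form a finite-dimensional space stable under the $\Lambda_i$. Hence a series $\sum[r_q]p^q$ whose coefficient function is quasi-twist recurrent, in the sense of \cite[Section 2]{WY26b}, is regular in base $p$. By the results of Kedlaya recalled there, this applies to the shadow of any series algebraic over $k((X))$, and to any $p$-adic algebraic number with bounded support. Theorem \ref{thm:D} thus shows that an algebraic shadow lies in some $\Qb(p^{1/T})$, and that a $p$-adic algebraic number with bounded support has finite support. Over $\Q_p$, both statements are due to Wang and Yuan \cite{WY26b}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:E}]
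Put $V=H^i_{\text{\'et}}(Y_{\overline K},\Q_p)^*$. This representation is effective, and the periods of $Y$ in degree $i$ are the values of the $G_K$-maps $V\to\Cp$. If $V$ is semistable over $K_T$, then so are its subquotients, and these periods are regular by Theorem \ref{thm:B}. By Tsuji's theorem \cite{Tsu99}, this proves (1).

In (2), $V$ is the rational Tate module of $Y$. It is semistable over $K_T$ if and only if $Y$ has semi-abelian reduction over $K_T$ (cf.\ \cite{CI99} and \cite[\S5.3]{Bre00}). So it remains to show that $V$ is semistable over some $K_T$ when the periods are regular.

Let $V_1$ be the common kernel of the $G_K$-maps $V\to\Cp$. Then $V/V_1$ embeds into a finite direct sum of their images, and each image is spanned by finitely many regular periods. By Theorem \ref{thm:B}, $V/V_1$ is semistable over some $K_T$. The weight $0$ has the same multiplicity in $V/V_1$ as in $V$, so $V_1$ has only the weight $1$.

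A polarization gives $V\cong V^*(1)$, so $V_1^*(1)$ is a quotient of $V$. It has only the weight $0$, and hence it is a quotient of $V/V_1$. Thus $V_1$ is semistable over $K_T$ as well. Since $V$ is potentially semistable, $G_{K_T}$ acts on $D_{\mathrm{pst}}(V)$ through a finite group. This action is trivial on $D_{\mathrm{pst}}(V_1)$ and on $D_{\mathrm{pst}}(V/V_1)$, so it is trivial. Hence $V$ is semistable over $K_T$.
\end{proof}

\begin{thebibliography}{WY26b}

\bibitem[AB17]{AB17} B. Adamczewski and J. P. Bell, \emph{A problem about Mahler functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{17} (2017), 1301--1355.

\bibitem[AS92]{AS92} J.-P. Allouche and J. Shallit, \emph{The ring of $k$-regular sequences}, Theoret. Comput. Sci. \textbf{98} (1992), 163--197.

\bibitem[Bec94]{Bec94} P.-G. Becker, \emph{$k$-regular power series and Mahler-type functional equations}, J. Number Theory \textbf{49} (1994), 269--286.

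\bibitem[Bel07]{Bel07} J. P. Bell, \emph{A generalization of Cobham's theorem for regular sequences}, S\'em. Lothar. Combin. \textbf{54A} (2005/07).

\bibitem[Ber02]{Ber02} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. \textbf{148} (2002), 219--284.

\bibitem[Bre00]{Bre00} C. Breuil, \emph{Groupes $p$-divisibles, groupes finis et modules filtr\'es}, Ann. of Math. (2) \textbf{152} (2000), 489--549.

\bibitem[Chr79]{Chr79} G. Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

\bibitem[CI99]{CI99} R. Coleman and A. Iovita, \emph{The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. \textbf{97} (1999), 171--215.

\bibitem[Cob69]{Cob69} A. Cobham, \emph{On the base-dependence of sets of numbers recognizable by finite automata}, Math. Systems Theory \textbf{3} (1969), 186--192.

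\bibitem[Fon90]{Fon90} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, The Grothendieck Festschrift II, Progr. Math. \textbf{87}, Birkh\"auser, 1990, 249--309.

\bibitem[Gao23]{Gao23} H. Gao, \emph{Breuil--Kisin modules and integral $p$-adic Hodge theory}, J. Eur. Math. Soc. \textbf{25} (2023), 3979--4032; arXiv:1905.08555.

\bibitem[GP21]{GP21} H. Gao and L. Poyeton, \emph{Locally analytic vectors and overconvergent $(\varphi,\tau)$-modules}, J. Inst. Math. Jussieu \textbf{20} (2021), 137--185.

\bibitem[Kat86]{Kat86} N. M. Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier \textbf{36} (1986), no. 4, 69--106.

\bibitem[Ked01a]{Ked01a} K. S. Kedlaya, \emph{The algebraic closure of the power series field in positive characteristic}, Proc. Amer. Math. Soc. \textbf{129} (2001), 3461--3470.

\bibitem[Ked01b]{Ked01b} K. S. Kedlaya, \emph{Power series and $p$-adic algebraic closures}, J. Number Theory \textbf{89} (2001), 324--339.

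\bibitem[Ked04]{Ked04} K. S. Kedlaya, \emph{A $p$-adic local monodromy theorem}, Ann. of Math. (2) \textbf{160} (2004), 93--184.

\bibitem[Ked10]{Ked10} K. S. Kedlaya, \emph{$p$-adic differential equations}, Cambridge Stud. Adv. Math. \textbf{125}, Cambridge University Press, 2010.

\bibitem[Ked17]{Ked17} K. S. Kedlaya, \emph{On the algebraicity of generalized power series}, Beitr. Algebra Geom. \textbf{58} (2017), 499--527.

\bibitem[Kis06]{Kis06} M. Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. \textbf{253}, Birkh\"auser, 2006, 459--496.

\bibitem[Lam86]{Lam86} D. Lampert, \emph{Algebraic $p$-adic expansions}, J. Number Theory \textbf{23} (1986), 279--284.

\bibitem[Laz62]{Laz62} M. Lazard, \emph{Les z\'eros d'une fonction analytique d'une variable sur un corps valu\'e complet}, Publ. Math. IH\'ES \textbf{14} (1962), 47--75.

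\bibitem[Poo93]{Poo93} B. Poonen, \emph{Maximally complete fields}, Enseign. Math. \textbf{39} (1993), 87--106.

\bibitem[Poy19]{Poy19} L. Poyeton, \emph{$(\varphi,\tau)$-modules diff\'erentiels et repr\'esentations potentiellement semi-stables}, arXiv:1912.02104.

\bibitem[SS19]{SS19} R. Sch\"afke and M. F. Singer, \emph{Consistent systems of linear differential and difference equations}, J. Eur. Math. Soc. \textbf{21} (2019), 2751--2792.

\bibitem[Tsu99]{Tsu99} T. Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. \textbf{137} (1999), 233--411.

\bibitem[WY26a]{WY26a} S. Wang and Y. Yuan, \emph{$p$-adic Hahn series with sparse support}, arXiv:2607.06944.

\bibitem[WY26b]{WY26b} S. Wang and Y. Yuan, \emph{The order types of the supports of $p$-adic algebraic Hahn series}, arXiv:2610.13014.

\end{thebibliography}

\end{document}
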